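\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CP}{\mathbb{C}P^\infty}
\newcommand{\MUp}{MU^\wedge_p}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cyclic power operations and exotic $\EE_\infty$ structures on complex bordism}
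\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $\EE_\infty$ ring structure on the complex bordism spectrum is not unique: the homotopy ring spectrum $MU$ has $2^{\aleph_0}$ refinements to an $\EE_\infty$ ring, no two of which become equivalent after completion at any prime. We tell them apart by solving the equation that expresses the cyclic power operation on the homology of $BU$ as a norm along a level structure. We also show that $MU$, and each of its $p$-completions, has a unique $\EE_n$ structure exactly when $n=2$. At odd primes, we construct a continuum of $\EE_\infty$ structures which differ as $\EE_3$ rings although their Steenrod and Dyer--Lashof operations agree.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many of the basic ring spectra of chromatic homotopy theory carry only one highly structured multiplication. Morava $E$-theories \cite{GH} and $KU$ \cite{BR} have unique $\EE_\infty$ structures, and Basterra and Mandell \cite{BaM} showed that $BP$ has a unique $\EE_4$ structure. A theorem of Chadwick and Mandell \cite{CM} implies that $MU$ has a unique $\EE_2$ structure. On the other hand, Hahn and Yuan \cite{HY} found that \emph{periodic} complex bordism has two different $\EE_\infty$ structures, one as a Thom spectrum and one as Snaith's $\Sigma^\infty_+BU[\beta^{-1}]$. Following a remark of Lawson about $MU^{tS^1}$, they asked for a catalogue of such ``forms''; see \cite{CL,QZ} for recent work on these rings. The exotic examples come from inverting a class or from a Tate construction, and so they leave open the more basic question of whether the $\EE_\infty$ structure on $MU$ itself is unique. We know of no earlier example of a second one.

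Here we answer this question in the negative, both integrally and at each prime. Our tool is Li's description \cite{Li} of the cyclic power operation on the homology of $BU$: it sends the universal function $h$ on the formal group to its norm along a level structure. In \cite{Li}, this formula is moved along $\EE_\infty$ maps and combined with Waring's formula in order to evaluate operations. We use it in the same way, but we also treat it as an \emph{equation} for the function. The solutions form a Galois representation which is an invariant of an $\EE_\infty$ ring. The results are summarized in \ref{sec:intro-infty} and \ref{sec:intro-n}.

\subsection{$\EE_\infty$ forms of $MU$}
\label{sec:intro-infty}

By a \emph{form} of $MU$ we mean an $\EE_\infty$ ring which is isomorphic to $MU$ as a homotopy ring spectrum, and similarly for $\MUp$. We count two forms as the same if there is any $\EE_\infty$ equivalence between them, so that no examples arise merely from transporting the standard structure along a ring automorphism.

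\begin{thm*}[Theorems \ref{thm:twisted} and \ref{thm:integral}]
For every prime $p$ there are forms $R_\lambda$ of $\MUp$, indexed by $\lambda\in\ZZ_p^\times$, which are pairwise inequivalent even as $H_\infty$ rings. There are $2^{\aleph_0}$ forms of $MU$, no two of which become equivalent after completion at any prime, and none of which receives an $\EE_\infty$ map from the standard $MU$.
\end{thm*}

To construct $R_\lambda$, we first find a form of $\MUp$ which has a spherical group ring as a tensor factor. Multiplication by $\lambda$ acts on that factor, and we twist by this automorphism along $\FF_p\subset\overline{\FF}_p$. The main calculation, Theorem \ref{thm:coherent}, finds all solutions of the norm equation in the homology of a product of copies of $BU$. It lets us recover $\lambda$ as an eigenvalue of Frobenius.

\subsection{$\EE_n$ forms of $MU$}
\label{sec:intro-n}

One can next ask how much commutativity is needed for uniqueness to fail. Define $\EE_n$ forms in the same way.

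\begin{thm*}[Theorem \ref{thm:En}]
Let $1\leq n\leq\infty$. All $\EE_n$ forms of $MU$ are equivalent if and only if $n=2$. The same holds for $\MUp$, for every prime $p$.
\end{thm*}

In particular, the uniqueness theorem for $BP$ has no analogue for $MU$. At odd primes, the failure at $n=3$ is already uncountable, and ordinary homology does not account for it:

\begin{thm*}[Theorem \ref{thm:chebyshev}]
For $p$ odd, there are $2^{\aleph_0}$ forms of $\MUp$ which are pairwise inequivalent as $\EE_3$ rings, but whose mod $p$ homology rings are isomorphic, compatibly with all Steenrod and Dyer--Lashof operations.
\end{thm*}

These are separated by the power operation on $MU$-homology. There is also a purely global source of examples: Theorem \ref{thm:integral} gives $2^{\aleph_0}$ forms of $MU$ which are standard at every prime and pairwise inequivalent as $\EE_3$ rings. We do not claim a classification of all forms.

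Several of our ingredients have precedents. The relation between power operations and norms goes back to Quillen \cite{Qui}, Ando \cite{And}, and Ando--Hopkins--Strickland \cite{AHS}, and Hahn and Yuan use a norm equation with constant coefficients for their obstruction. The mod $p$ formulas of Lemma \ref{lem:kochman} are due to Kochman \cite{Koc} (see also \cite{Pri}). Twisting by Frobenius is how Morava \cite{Mor} obtains forms of $K$-theory, and our global examples imitate Rector's loop structures on $S^3$ \cite{Rec}. The Thom spectrum over $Sp/U$ was considered by Baker, Gilmour, and Reinhard \cite{BGR}, and Baker and Morava \cite{BMo} showed that $MU\simeq MSp\otimes\Sigma^\infty_+Sp/U$ away from $2$. Finally, Theorem \ref{thm:chebyshev} is modeled on the two $\lambda$-ring structures on $\ZZ[y]$, the toric one and the Chebyshev one \cite{Cla}.

\section{Preliminaries}

Throughout, $p$ is a prime, $H_*(-)$ is homology with $\FF_p$ coefficients, and $\kk=\overline{\FF}_p$. A class of degree $2j$ has \emph{weight} $j$. We write $E[X]$ for $E\otimes\Sigma^\infty_+X$.

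\subsection{Power operations}
\label{sec:powerops}

Let $MP$ be the $\EE_\infty$ Thom spectrum of $J\colon BU\times\ZZ\to\mathrm{Pic}(\bS)$, so that $MP_*=MU_*[u^{\pm1}]$. Dividing by powers of $u$, we identify $MP_0(R)$ with $\bigoplus_jMU_{2j}(R)$. Let $\GG$ be the formal group over $MP_0$, with its coordinate $x$. Put $\langle p\rangle(x)=[p](x)/x$, and let $v_1$ be the coefficient of $x^p$ in $[p](x)$.

Suppose $T$ is an $\EE_\infty$ $MP$-algebra whose homotopy is even and $p$-torsion free. Its additive cyclic power operation is a ring homomorphism
\[P\colon T_0\to T^0(BC_p)/I_{\mathrm{tr}}=T_0[[z]]/\langle p\rangle(z).\]
The target carries the universal level structure on $\GG$, whose points have coordinates $[a](z)$ for $a\in\FF_p$. Given a power series $e$ over $T_0$, let $e^P$ be the result of applying $P$ to its coefficients. Here is the formula on which everything below rests.

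\begin{fact}[{\cite[Section 3]{Li}}]
\label{fact:norm}
Write $MP_0(MP)=MP_0[b_0^{\pm1},b_1,b_2,\ldots]$, where the coordinate of the right factor is $b_0\,x\,h(x)$ with $h(x)=1+b_1x+b_2x^2+\cdots$. Let $x'=\prod_{a\in\FF_p}(x+_\GG[a](z))$. Then
\[P(b_0)=b_0^p\prod_{a\in\FF_p}h([a](z)),\qquad h^P(x')=\prod_{a\in\FF_p}\frac{h(x+_\GG[a](z))}{h([a](z))}.\]
The second formula also holds in $MP_0(BU)\cong MP_0(MU)=MP_0[b_1,b_2,\ldots]$.
\end{fact}

We use two reductions of $P$. The first is its leading term. Recall that $P$ is restricted from the total operation $T_0\to T^0(B\Sigma_p)$. Localized at $p$, the first reduced cohomology group of $B\Sigma_p$ with coefficients in $T_0$ is $T_0/p$ in degree $2p-2$, and it restricts isomorphically to $BC_p$. Also, the $z$-adic associated graded of the target of $P$ is $(T_0/p)[z]$. So there is a unique $\theta(f)\in T_0/p$ with
\[P(f)\equiv f^p+\theta(f)z^{p-1}\mod z^p.\]
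Since $P$ is a ring homomorphism and $p\equiv-v_1z^{p-1}$ mod $z^p$ in its target, we have
\begin{equation}
\label{eq:theta}
\theta(fg)=f^p\theta(g)+g^p\theta(f),\qquad
\theta\Bigl(\sum f_i\Bigr)=\sum\theta(f_i)+v_1\,\frac{(\sum f_i)^p-\sum f_i^p}{p}.
\end{equation}
In particular, $\theta(f)$ depends only on $f$ mod $p^2$.

The second reduction is to ordinary homology. Let $R$ be an $\EE_\infty$ ring with $H_*(R)$ even. Then $H_*(R)$ is $\pi_0$ of the $\EE_\infty$ ring $(MP\otimes_{MU}H\FF_p)\otimes R$, in which the transfer vanishes, and we get a ring homomorphism
\[P\colon H_*(R)\to H_*(R)[[z]],\qquad P(f)=\sum_{i\geq0}Q_i(f)z^{(p-1)i}.\]
Up to sign, $Q_i$ is the Dyer--Lashof operation taking weight $j$ to weight $pj+(p-1)i$. We have $Q_0(f)=f^p$, and $Q_1$ is the reduction of $\theta$. We extend $P$ to $H_*(R;\kk)$ by setting $P(c)=c^p$ for $c\in\kk$.

All of these operations commute with $H_\infty$ maps. For $\EE_n$ maps, we have the following.

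\begin{lemma}
\label{lem:natural}
Let $R\to R'$ be an $\EE_n$ map between $\EE_\infty$ rings for which the operations in question are defined. If $n\geq2i+1$, then it commutes with $Q_i$ on $H_*(-)$. If $n\geq3$, then it commutes with $\theta$ on $MP_0(-)$.
\end{lemma}

\begin{proof}
An $\EE_n$ map commutes with the restriction of the total operation to $\mathrm{Conf}_p(\mathbb{R}^n)/\Sigma_p$. By F.~Cohen's calculation \cite[Chapter III]{CLM}, the mod $p$ homology of this space for $n=2i+1$ maps isomorphically onto the part of $H_*(B\Sigma_p)$ in degrees at most $2(p-1)i$. This gives the first claim. For $i=1$, it shows that the $p$-local reduced $T^0$-cohomology of this space is $T_0/p$, and that restriction from $B\Sigma_p$ records exactly the leading term $\theta(f)$.
\end{proof}

\subsection{Forms of $MU$}

\begin{defn}
An \emph{$\EE_n$ form} of $MU$ (resp.\ of $\MUp$) is an $\EE_n$ ring which is isomorphic to $MU$ (resp.\ to $\MUp$) as a homotopy ring spectrum. A \emph{form} is an $\EE_\infty$ form. The \emph{standard} form is the one given by the Thom spectrum construction.
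\end{defn}

Let's record how to recognize a form at one prime, and how to assemble forms given at all primes.

\begin{lemma}
\label{lem:recognition}
Let $R$ be a connective $p$-complete $\EE_\infty$ ring with even homotopy. If $H_*(R)$ is polynomial on one generator in each positive weight, then $R$ is a form of $\MUp$.
\end{lemma}

\begin{proof}
Choose a complex orientation $x_R$, with ring map $f\colon MU\to R$. Then $MU_*(R)$ is a polynomial algebra over $\pi_*R$ on classes coming from $MU_*(MU)$; in particular it is even. The Atiyah--Hirzebruch spectral sequence for $(MU/p)_*(R)$ is also even, so $MU_*(R)\to H_*(R)$ is onto. Hence $H_*(R)$ is generated by the Hurewicz image and the classes $f_*(b_j)$.

If $f_*(b_j)$ is decomposable, there must therefore be an $r\in\pi_{2j}R$ with indecomposable Hurewicz image. Replacing $x_R$ by $x_R+rx_R^{j+1}$ adds this image to $f_*(b_j)$ and fixes $f_*(b_i)$ for $i<j$. Doing so for $j=1,2,\ldots$ as needed, we reach an orientation for which $f_*\colon H_*(MU)\to H_*(R)$ is an isomorphism. Its $p$-completion is an equivalence.
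\end{proof}

\begin{lemma}
\label{lem:gluing}
For each prime $p$, let $R^{(p)}$ be an $\EE_\infty$ ring and $f_p\colon\MUp\to R^{(p)}$ an equivalence of homotopy rings. Then there is an $\EE_\infty$ ring $R$, an equivalence of homotopy rings $f\colon MU\to R$, and $\EE_\infty$ equivalences $R^\wedge_p\simeq R^{(p)}$ carrying $f$ to $f_p$.
\end{lemma}

\begin{proof}
Let $\widehat R=\prod_pR^{(p)}$, and let $\hat f\colon MU\to\widehat R$ have components $f_p$. Since $MU_\QQ$ is the free rational $\EE_\infty$ ring on a set of polynomial generators, there is an $\EE_\infty$ map $MU_\QQ\to\widehat R_\QQ$ which agrees with $\hat f_\QQ$ on homotopy groups, and hence as a map of spectra. Set $R=MU_\QQ\times_{\widehat R_\QQ}\widehat R$. The fiber of $R\to\widehat R$ is rational, so $R^\wedge_p\simeq R^{(p)}$. The exact sequence $0\to\ZZ\to\QQ\oplus\widehat\ZZ\to\widehat\ZZ\otimes\QQ\to0$ identifies $\pi_*R$ with $MU_*\subset MU_*\otimes\QQ$. The complex orientations of $MU_\QQ$ and $\widehat R$ agree in $\widehat R_\QQ$, so they lift to one of $R$. The resulting ring map $f$ is the identity on $MU_*$.
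\end{proof}

\section{Operations on mod $p$ homology}

In ordinary homology the formal group is additive, so in this section
\[x'=\prod_{a\in\FF_p}(x+az)=x^p-z^{p-1}x.\]
We first extract formulas for the $Q_i$ from the norm equation, then solve the equation over products of copies of $BU$, and finally apply this to the two spaces from which our forms are built.

\subsection{Coherent series}

\begin{defn}
Let $R$ be an $\EE_\infty$ ring with $H_*(R)$ even. A series $e(x)=1+e_1x+e_2x^2+\cdots$ with $e_j\in H_{2j}(R;\kk)$ is \emph{coherent} if
\begin{equation}
\label{eq:coherent}
e^P(x')=\prod_{a\in\FF_p}\frac{e(x+az)}{e(az)}.
\end{equation}
Let $\Coh(R)$ be the set of coherent series. Define $\sigma_j(e)$ by $x\frac{d}{dx}e(x)=e(x)\sum_{j\geq1}\sigma_j(e)x^j$.
\end{defn}

The set $\Coh(R)$ is a group under multiplication, and each $\sigma_j$ takes products to sums. Since $e^{p^N}\equiv1$ mod $x^{p^N}$, we can raise series to $p$-adic powers, so $\Coh(R)$ is a $\ZZ_p$-module. It is stable under $x\mapsto cx$ for $c\in\FF_p^\times$. It is also stable under the automorphism $\Fr$ of $H_*(R;\kk)=H_*(R)\otimes\kk$ which is the identity on $H_*(R)$ and the Frobenius on $\kk$. The pair $(\Coh(R),\Fr)$ depends only on the $H_\infty$ ring $R$.

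By Fact \ref{fact:norm}, the series $h$ over $H_*(BU)\cong H_*(MU)$ is coherent. We write $s_j=\sigma_j(h)$. This class is primitive in $H_*(BU)$, and $s_j\equiv jb_j$ mod decomposables.

\begin{lemma}
\label{lem:kochman}
Let $e$ be coherent and let $\sigma_j=\sigma_j(e)$. Then:
\begin{enumerate}
\item $Q_i(\sigma_j)=\binom{j+i-1}{i}\sigma_{pj+(p-1)i}$ for $i\geq0$.
\item $Q_{pi}(\sigma_j)=\sigma_{j+(p-1)i}^p$ for $1\leq j\leq p-1$ and $i\geq 0$. In particular, $Q_{pj}(\sigma_j)=\sigma_j^{p^2}$.
\item In $H_*(BU)$, $Q_i(b_j)\equiv-\binom{j+i-1}{j}b_{pj+(p-1)i}$ mod decomposables for $i\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We need a version of Waring's formula at the prime $p$. Taking the logarithmic derivative of $\prod_a(t-x-az)=t^p-z^{p-1}t-x'$ with respect to $t$ gives
\[\sum_{a\in\FF_p}\frac1{t-x-az}=\frac{-z^{p-1}}{t^p-z^{p-1}t-x'}.\]
Expanding in $t^{-1}$ and matching coefficients of $t^{-n-1}$, we find
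\begin{equation}
\label{eq:waring}
\sum_{a\in\FF_p}(x+az)^n=-\sum_{\substack{j\geq0,\ i\geq1\\ pj+(p-1)i=n}}\binom{j+i-1}{j}z^{(p-1)i}(x')^j.
\end{equation}
The logarithmic derivative of \eqref{eq:coherent} with respect to $x$ is
\[-z^{p-1}\sum_{j\geq1}P(\sigma_j)(x')^{j-1}=\sum_{n\geq1}\sigma_n\sum_{a\in\FF_p}(x+az)^{n-1}.\]
Substitute \eqref{eq:waring} and compare powers of $x'$ to get (1). The case $i=0$ says $\sigma_{pj}=\sigma_j^p$. Since $\binom{pi+j-1}{pi}\equiv1$ mod $p$ for $1\leq j\leq p-1$, (2) follows. For (3), note that mod decomposables \eqref{eq:coherent} reads $\sum_jP(b_j)(x')^j=\sum_nb_n\sum_a((x+az)^n-(az)^n)$, and apply \eqref{eq:waring} again.
\end{proof}

\subsection{The case of $BU^{\times r}$}

Let $h_1,\ldots,h_r$ be the copies of $h$ over $H_*(BU^{\times r};\kk)$. Denote their coefficients by $b_{\alpha,j}$, and put $s_{\alpha,j}=\sigma_j(h_\alpha)$.

\begin{theorem}
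\label{thm:coherent}
Every coherent series over $H_*(BU^{\times r};\kk)$ has the form
\[\prod_{\alpha=1}^r\prod_{c\in\FF_p^\times}h_\alpha(cx)^{n_{\alpha,c}},\qquad n_{\alpha,c}\in\ZZ_p.\]
\end{theorem}

\begin{rmk}
What matters for us is that no new solutions appear over $\kk$: all of these series are fixed by $\Fr$. A twist by Frobenius therefore cannot be undone by a change of generators.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
Let $e$ be coherent. We will show that, after dividing by a product as above with integer exponents, $e$ is the $p$-th power of a series $\tilde e$. Our ring is a domain, so $\tilde e$ is again coherent. The theorem then follows by iterating.

\emph{Step 1: for $1\leq j\leq p-1$, the class $f=\sigma_j(e)$ is an $\FF_p$-linear combination of the $s_{\alpha,j}$.} As polynomial generators we use the $s_{\alpha,n}$ with $p\nmid n$ and the $b_{\alpha,n}$ with $p\mid n$. For reasons of weight, $f$ is a polynomial of degree less than $p$ in the $s_{\alpha,n}$ with $n<p$. To see that it is linear, it is enough to show that $\partial^2f/\partial s\,\partial\tilde s=0$ whenever $s=s_{\alpha,l}$ and $\tilde s=s_{\beta,m}$ with $l+m\leq j$. Such pairs exist only for $p$ odd.

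By Lemma \ref{lem:kochman}(1),
\[g=Q_{p-l}(s)=\tbinom{p-1}{p-l}s_{\alpha,\,pl+(p-1)(p-l)},\qquad
\tilde g=Q_l(\tilde s)=\tbinom{m+l-1}{l}s_{\beta,\,pm+(p-1)l}.\]
Both binomial coefficients are units, and the two weights are congruent to $l$ and $-l$ mod $p$. After rescaling, $g$ and $\tilde g$ are thus two different members of our set of generators. Now let $n<p$ and $0\leq i\leq p$. If $i\in\{0,p\}$, then $Q_i(s_{\gamma,n})$ is a $p$-th power. Otherwise it is a multiple of the generator $s_{\gamma,\,pn+(p-1)i}$, whose weight determines $n$ and $i$. So, writing $Z=z^{p-1}$ and working mod $Z^{p+1}$, we have
\[\frac{\partial P(s)}{\partial g}=Z^{p-l},\qquad\frac{\partial P(\tilde s)}{\partial\tilde g}=Z^{l},\]
and all other derivatives of the $P(s_{\gamma,n})$ with respect to $g$ or $\tilde g$ vanish. Applying the chain rule to $P(f)$ and taking the coefficient of $Z^p$ gives
\[\frac{\partial^2Q_p(f)}{\partial g\,\partial\tilde g}=\left(\frac{\partial^2f}{\partial s\,\partial\tilde s}\right)^p.\]
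The left side is zero, since $Q_p(f)$ is a $p$-th power by Lemma \ref{lem:kochman}(2). Hence $f=\sum_\alpha c_\alpha s_{\alpha,j}$ with $c_\alpha\in\kk$. The identity $Q_{pj}(f)=f^{p^2}$, which also holds for each $s_{\alpha,j}$, now gives $c_\alpha^p=c_\alpha^{p^2}$. So $c_\alpha\in\FF_p$.

\emph{Step 2: after division, $e$ is a series in $x^p$ whose coefficients are killed by $Q_1$.} We have $\sigma_j(h_\alpha(cx))=c^js_{\alpha,j}$, and the matrix $(c^j)$ with $c\in\FF_p^\times$ and $1\leq j\leq p-1$ is invertible. By Step 1, we can divide $e$ by a product of the $h_\alpha(cx)$ so that $\sigma_1(e)=\cdots=\sigma_{p-1}(e)=0$. Then every $\sigma_n(e)$ vanishes by Lemma \ref{lem:kochman}(2), and $e$ is a series in $x^p$. Differentiating \eqref{eq:coherent} with respect to $z$ gives $\sum_n\frac{\partial P(e_{pn})}{\partial z}(x')^{pn}=0$, so $Q_1(e_{pn})=0$ for all $n$.

\emph{Step 3: if $Q_1(f)=0$, then $f$ is a $p$-th power.} This time use the generators $b_{\alpha,n}$. Since $P$ is a ring homomorphism,
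\[Q_1(f)=\sum_{\alpha,n}\left(\frac{\partial f}{\partial b_{\alpha,n}}\right)^pQ_1(b_{\alpha,n}).\]
Suppose some $\partial f/\partial b_{\alpha,n}$ is nonzero, and choose one with $n$ maximal. By Lemma \ref{lem:kochman}(3), the derivative of $Q_1(f)$ with respect to $b_{\alpha,\,pn+p-1}$ is $-(\partial f/\partial b_{\alpha,n})^p\neq0$, a contradiction. So all partial derivatives of $f$ vanish, and $f$ is a $p$-th power because $\kk$ is perfect.

Steps 2 and 3 together show that $e=\tilde e^{\,p}$.
\end{proof}

\subsection{The case of $BSp$ and $Sp/U$}

Consider the infinite loop maps $BSp\to BU$ and $Sp/U\to BU$. The first forgets the quaternionic structure, and the second is the fiber of quaternionification $BU\to BSp$. Their effect on homology is classical, and we recall it in the shape we need.

\begin{lemma}
\label{lem:sp}
Both maps are injective on mod $p$ homology.
\begin{enumerate}
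\item $H_*(BSp)$ is polynomial on the coefficients of $x^2,x^4,\ldots$ in $h(x)h(-x)$.
\item For $p=2$, $H_*(Sp/U)=\FF_2[s_1,s_3,s_5,\ldots]$.
\item For $p$ odd, $H_*(Sp/U)$ contains all coefficients of $h(x)/h(-x)$, and it is polynomial on those of odd weight.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $H_*(BSp)$ is polynomial on the reduced homology of $\mathbb{H}P^\infty$, onto which that of $\CP$ surjects. The composite $\CP\to BSp\to BU$ classifies $L+\bar L-2$, where $L$ is the tautological bundle. So the generators map to the coefficients in (1). These are $b_j^2$ for $p=2$, and $2b_{2j}$ mod decomposables for $p$ odd, so they are algebraically independent.

Dually, quaternionification sends the generators of $H^*(BSp)$ to $c_j^2$ for $p=2$, and to $\pm2c_{2j}$ mod decomposables for $p$ odd. Thus $H^*(BU)$ is free over $H^*(BSp)$, and by the Eilenberg--Moore spectral sequence $H^*(Sp/U)$ is the quotient of $H^*(BU)$ by these classes. So $H_*(Sp/U)$ is a subring of $H_*(BU)$ with the Poincar\'e series of a polynomial ring on one generator in each odd weight. For $p=2$ it contains the $s_j$, because primitive classes annihilate the ideal $(c_1^2,c_2^2,\ldots)$. For $p$ odd it contains the coefficients of $h(x)/h(-x)$, because $L-\bar L$ has trivial quaternionification. In odd weights these classes are indecomposable in $H_*(BU)$, so (2) and (3) follow by counting dimensions.
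\end{proof}

We now take the Thom spectrum over one of the two spaces and the group ring on the other. Put
\[(X,Y)=\begin{cases}(Sp/U,\ BSp)&\text{if }p=2,\\(BSp,\ Sp/U)&\text{if $p$ is odd,}\end{cases}
\qquad\qquad R=(MX[Y])^\wedge_p,\]
where $MX$ is the $\EE_\infty$ Thom spectrum of $X\to BU\to\mathrm{Pic}(\bS)$. From here on, the unadorned letter $R$ means this ring. The $\EE_\infty$ map $MX[Y]\to MU[BU]$ and the Thom isomorphism give an inclusion
\begin{equation}
\label{eq:inclusion}
H_*(R)=H_*(X)\otimes H_*(Y)\subset H_*(BU\times BU)
\end{equation}
which commutes with $P$.

\begin{prop}
\label{prop:R}
The ring $R$ is a form of $\MUp$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sp}, $H_*(R)$ is polynomial on one generator in each positive weight. We chose $X$ so that $H_*(MX)$ contains an indecomposable of $H_*(MU)$ in each weight $p^i-1$. Let $\mathcal A$ be the Steenrod algebra and $(\beta)$ the two-sided ideal generated by the Bockstein. The image of $H_*(MU)$ in $\mathcal A_*$ is the dual of $\mathcal A/(\beta)$, which is polynomial on classes of weights $p^i-1$, so $H_*(MX)$ maps onto it. By \cite[Theorem 4.4]{MM}, $H^*(MX)$ is then free over $\mathcal A/(\beta)$ on even generators. Its Adams spectral sequence is therefore concentrated in even stems \cite{Mil}, and $\pi_*MX_{(p)}$ is even. Since $Y$ has even homology, $\pi_*R$ is even as well. Now apply Lemma \ref{lem:recognition}.
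\end{proof}

\section{Example calculations}

Before constructing the families, let's work through two small calculations. The first already shows that uniqueness fails at $p=2$, and the second is the basis for Section \ref{sec:chebyshev}.

\subsection{The operations $Q_1$ and $Q_3$ on $M(Sp/U)[BSp]$}

\begin{prop}
\label{prop:two}
Let $p=2$. Let $R'$ be a form of $MU^\wedge_2$ with an isomorphism of graded $\kk$-algebras $H_*(R';\kk)\cong H_*(R;\kk)$ commuting with $P$; for example, $R'=R$. Then $R'$ is not $\EE_3$ equivalent to the standard form, and there is no $\EE_7$ map from the standard $MU$ to $R'$.
\end{prop}

\begin{proof}
Lemma \ref{lem:kochman}(3) shows that in $H_*(MU)$,
\[Q_3(b_1)\equiv b_5\equiv Q_1(b_2)\quad\text{mod decomposables.}\]
Under \eqref{eq:inclusion}, the weight $2$ part of $H_*(R;\kk)$ is spanned by the squares $s_{1,1}^2$ and $b_{2,1}^2$. So $Q_1$ vanishes on it, and the first claim follows from Lemma \ref{lem:natural}.

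Suppose $f\colon MU\to R'$ is an $\EE_7$ map. The class $b_1$ has nonzero image under $MU\to R'\to H\FF_2$, so $f_*(b_1)=cs_{1,1}$ with $c\neq0$. Then $Q_3(f_*b_1)=c^2s_{1,5}$ is indecomposable, while $Q_1(f_*b_2)=0$. This contradicts the displayed relation.
\end{proof}

\subsection{The operation $\theta$ on $t+t^{-1}$}

Let $T$ be as in Section \ref{sec:powerops}, and consider the group ring $T[\ZZ]$, with $\pi_0=T_0[t^{\pm1}]$. Since $\ZZ$ is discrete, $P(t)=t^p$, and so $\theta(t)=\theta(t^{-1})=0$. The sum of these two classes behaves differently.

\begin{lemma}
\label{lem:cheb}
Suppose that $p$ is odd and that $T_0/p$ is a domain in which $v_1\neq0$. Let $f=c(t+t^{-1})+a$, where $a,c\in T_0$ and $c\notin pT_0$. Then $f^p$ does not divide $\theta(f)$ in $(T_0/p)[t^{\pm1}]$.
\end{lemma}

\begin{proof}
From \eqref{eq:theta},
\[\theta(f)=\theta(c)(t^p+t^{-p})+\theta(a)+v_1\,\frac{f^p-c^pt^p-c^pt^{-p}-a^p}{p}.\]
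Only exponents between $-p$ and $p$ occur. If this is a multiple of $f^p=c^p(t^p+t^{-p})+a^p$, it must therefore be a constant multiple, and the coefficients of $t^{p-1}$ and $t^{p-2}$ must vanish. These coefficients are
\[v_1c^{p-1}a\qquad\text{and}\qquad v_1\left(c^p+\tfrac{p-1}2c^{p-2}a^2\right).\]
If the first is zero then $a=0$ in $T_0/p$, and then the second is not zero.
\end{proof}

\section{Results for $\MUp$ and $MU$}

\subsection{All primes: twisted forms}

Let $\bS_\kk$ be the spherical Witt vectors of $\kk$ \cite[Example 5.2.7]{Lur}. This is a $p$-complete $\EE_\infty$ ring with $\pi_0\bS_\kk=W(\kk)$ and $H\FF_p\otimes\bS_\kk=H\kk$, whose underlying spectrum is the completion of a sum of copies of $\bS$. It has an automorphism $\varphi$ lifting the Frobenius. We use the following version of Lang's theorem.

\begin{fact}[see {\cite[Section 4.1]{Kat}}]
\label{fact:lang}
Let $V$ be a finite free $W(\kk)$-module and $F\colon V\to V$ a $\varphi$-semilinear bijection. Then $F-1$ is surjective, and $\ker(F-1)\otimes_{\ZZ_p}W(\kk)\to V$ is an isomorphism.
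\end{fact}

A unit $\lambda\in\ZZ_p^\times$ acts naturally on every $p$-complete spectrum. In particular it acts on $Y^\wedge_p$ and $BU^\wedge_p$ by compatible infinite loop maps. Since $R=(MX[Y^\wedge_p])^\wedge_p$, we get an $\EE_\infty$ automorphism $[\lambda]$ of $R$. In terms of \eqref{eq:inclusion}, its effect on homology is
\begin{equation}
\label{eq:lambda}
h_1\mapsto h_1,\qquad h_2\mapsto h_2^\lambda.
\end{equation}
Indeed, multiplication by an integer $n$ on $BU$ sends the grouplike series $h$ to $h^n$, and multiplication by an element of $p^N\ZZ_p$ sends it to a series congruent to $1$ mod $x^{p^N}$.

\begin{defn}
Let $R_\kk=(R\otimes\bS_\kk)^\wedge_p$. Define $R_\lambda$ to be the equalizer, in $\EE_\infty$ rings, of the identity and the automorphism $[\lambda]\otimes\varphi$ of $R_\kk$.
\end{defn}

\begin{theorem}
\label{thm:twisted}
For every prime $p$ and every $\lambda\in\ZZ_p^\times$, the ring $R_\lambda$ is a form of $\MUp$. If $R_\lambda$ and $R_{\lambda'}$ are equivalent as $H_\infty$ rings, then $\lambda=\lambda'$. If $\lambda\neq1$, then $R_\lambda$ is not $H_\infty$ equivalent to the standard form.
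\end{theorem}

\begin{rmk}
For $p$ odd, one can see $\lambda$ mod $p$ in a single operation. The group $H_2(R_\lambda)$ is spanned by $y=cs_{2,1}$, where $c\in\kk^\times$ satisfies $\lambda c^p=c$. Lemma \ref{lem:kochman}(2) then gives
\[Q_p(y)=c^ps_{2,1}^{p^2}=\lambda\,y^{p^2},\]
whereas $Q_p(b_1)=b_1^{p^2}$ in the standard form.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
The groups $\pi_nR_\kk=\pi_nR\otimes_{\ZZ_p}W(\kk)$ are finite free, and $[\lambda]\otimes\varphi$ acts on them by semilinear bijections. By Fact \ref{fact:lang}, $\pi_*R_\lambda$ is the ring of fixed points, so it is even and connective, and the $\EE_\infty$ map $R_\lambda\otimes\bS_\kk\to R_\kk$ is a $p$-adic equivalence. Taking homology, we obtain an isomorphism of graded $\kk$-algebras
\begin{equation}
\label{eq:basechange}
H_*(R_\lambda;\kk)\cong H_*(R;\kk)
\end{equation}
which commutes with $P$. Lifts of a basis of the indecomposables of $H_*(R_\lambda)$ are polynomial generators over $\kk$, and hence over $\FF_p$. So $R_\lambda$ is a form by Lemma \ref{lem:recognition}.

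For any form $R'$, consider the set of eigenvalues of Frobenius
\[\Lambda(R')=\{\mu\in\ZZ_p:\Fr(e)=e^\mu\text{ for some }e\in\Coh(R')\text{ with }e\neq1\}.\]
This is an invariant of the $H_\infty$ ring $R'$. Note that $\Coh(R')$ is a torsion free $\ZZ_p$-module, because $H_*(R';\kk)$ is a domain. Theorem \ref{thm:coherent} with $r=1$ therefore gives $\Lambda(\MUp)=\{1\}$ for the standard form.

Under \eqref{eq:basechange}, the automorphism $\Fr$ of the left side corresponds to $[\lambda]_*\otimes\varphi$, since both are $\varphi$-semilinear and fix $H_*(R_\lambda)$. By Theorem \ref{thm:coherent} with $r=2$, every $e\in\Coh(R_\lambda)$ can be written as $e^{(1)}e^{(2)}$, where $e^{(\alpha)}$ is a product of $p$-adic powers of the series $h_\alpha(cx)$. By \eqref{eq:lambda},
\[\Fr(e)=e^{(1)}\bigl(e^{(2)}\bigr)^\lambda.\]
Suppose this equals $e^\mu$. Specializing $h_2$ to $1$ gives $(e^{(1)})^{\mu-1}=1$, and specializing $h_1$ to $1$ gives $(e^{(2)})^{\mu-\lambda}=1$. If $e\neq1$, it follows that $\mu\in\{1,\lambda\}$.

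On the other hand, $\lambda$ does occur. By Lemma \ref{lem:sp}, we can take $e=h_2(x)^2$ if $p=2$, and $e=h_2(x)/h_2(-x)$ if $p$ is odd. So $\Lambda(R_\lambda)\cup\{1\}=\{1,\lambda\}$, which proves the remaining claims.
\end{proof}

\subsection{Odd primes: Chebyshev forms}
\label{sec:chebyshev}

Let $N=MSO[\frac12]$, an $\EE_\infty$ $MU$-algebra. Both $\pi_*N$ and, for $p$ odd, $H_*(N)$ are polynomial on one generator in each positive even weight. We will adjoin the missing generators, making a choice in each odd weight $j\geq3$.

Let $\Gamma$ be a commutative monoid with a weight homomorphism $\Gamma\to\ZZ$. Let $MU\{\Gamma\}$ be the $\EE_\infty$ Thom spectrum over $(BU\times\ZZ)\times_\ZZ\Gamma$, and put $N\{\Gamma\}=N\otimes_{MU}MU\{\Gamma\}$. This construction is functorial in $\Gamma$. The evident map $MU\{\Gamma\}\to MP[\Gamma]$ is the inclusion of a summand, and it shows that $\pi_*N\{\Gamma\}$ is the monoid algebra of $\Gamma$ over $\pi_*N$, with elements of $\Gamma$ in their given weights.

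Take symbols $w$ of weight $1$ and $t$ of weight $0$, and consider the monoids
\[\Gamma_j=\{w^at^b:a\geq j|b|\}\ \supset\ \Gamma_j^+=\{w^at^b:a\geq jb\geq0\}\ \supset\ w^\NN.\]
The group $C_2$ acts on $\Gamma_j$ by $t\mapsto t^{-1}$, fixing $w^\NN$. We get two $\EE_\infty$ algebras over $N\{w^\NN\}$, each with a distinguished class $y_j$ of weight $j$:
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\toprule
toric & $A_j=N\{\Gamma_j^+\}$ & $y_j=w^jt$\\
Chebyshev & $B_j=N\{\Gamma_j\}^{hC_2}$ & $y_j=w^j(t+t^{-1})$\\
\bottomrule
\end{tabular}
\end{center}
Both have homotopy ring $\pi_*N[w,y_j]$. For $B_j$, this holds because $2$ is invertible, so that the homotopy is the ring of invariants; its basis, consisting of the $w^a$ and the $w^a(t^b+t^{-b})$ with $a\geq jb>0$, is unitriangular with respect to the monomials $w^{a-jb}y_j^b$.

For a subset $S\subset\{3,5,7,\ldots\}$, let $C_S$ be the tensor product over $N\{w^\NN\}$ of the $B_j$ for $j\in S$ and the $A_j$ for the other odd $j\geq3$. It is a free $N$-module on the monomials in $w,y_3,y_5,\ldots$.

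\begin{theorem}
\label{thm:chebyshev}
Let $p$ be odd. Each $(C_S)^\wedge_p$ is a form of $\MUp$. No two of them are equivalent as $\EE_3$ rings, and none is $\EE_3$ equivalent to the standard form. The rings $H_*(C_S)$ are all isomorphic, compatibly with the Steenrod and Dyer--Lashof operations.
\end{theorem}

\begin{proof}
The homotopy of $C_S$ is even and $H_*(C_S)=H_*(N)[w,y_3,y_5,\ldots]$, so the first claim follows from Lemma \ref{lem:recognition}.

We next compute $P$ on monoid elements. An element $\gamma\in\Gamma$ of weight $j>0$ determines an $\EE_\infty$ map $MU\{j\NN\}\to N\{\Gamma\}$. The source also maps to $MU\{\ZZ\}=MP$, and this identifies its $MP$-homology with the summand $MP_0[b_0^j,b_1,b_2,\ldots]$ of $MP_0(MP)$, the generator of $j\NN$ becoming $b_0^j$. By Fact \ref{fact:norm},
\begin{equation}
\label{eq:monoid}
P(\gamma)=\gamma^p\kappa^j,\qquad\kappa=\prod_{a\in\FF_p}h([a](z)),
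\end{equation}
where the coefficients of $h$ are mapped along $MP_0(MU)\to MP_0(N)$.

In mod $p$ homology the $p$-th power map is additive, so \eqref{eq:monoid} gives $P(y_j)=y_j^p\kappa^j$ in both $H_*(A_j)$ and $H_*(B_j)$. Moreover, $w$ and the $y_j$ are spherical. So the $H_*(N)$-algebra isomorphism $H_*(C_S)\cong H_*(C_{S'})$ matching the generators respects all Steenrod and Dyer--Lashof operations.

It remains to separate the rings. Call $j$ a \emph{toric weight} of a form $R'$ if there is an $f\in MU_{2j}(R')\subset MP_0(R')$ such that the image of $f$ in $H_*(R')$ is indecomposable and $f^p$ divides $\theta(f)$ in $MP_0(R')/p$. By Lemma \ref{lem:natural}, the set of toric weights depends only on the $\EE_3$ ring $R'$. The condition involves only $f$ mod $p^2$, so for $R'=(C_S)^\wedge_p$ we may test it in $MP_0(C_S)$.

The standard form has no toric weights, since there $Q_1$ takes indecomposables to indecomposables by Lemma \ref{lem:kochman}(3). By \eqref{eq:monoid}, the weight $1$ and all odd $j\geq3$ outside $S$ are toric weights of $C_S$. We claim that no $j\in S$ is one. Then $S$ can be recovered from the toric weights, and we are done.

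Let $j\in S$, and let $T=N\otimes_{MU}MP$. Then $T_0/p\cong\pi_*N/p$ is a domain. In it $v_1\neq0$, since $v_1\equiv[\mathbb{C}P^{p-1}]$ mod $p$ and this manifold has signature $1$. We have $T[\ZZ]=N\{w^\ZZ t^\ZZ\}$. Map $B_j$ to this ring using the inclusion of $\Gamma_j$, and map the other factors of $C_S$ to it using $w^at^b\mapsto w^a$. Together with $MP\to T$, this defines a map of $\EE_\infty$ $MP$-algebras
\[MP\otimes C_S\to T[\ZZ].\]
A class $f\in MU_{2j}(C_S)$ with indecomposable image is $cy_j$ plus terms not involving $y_j$, where $c\in\ZZ[\frac12]$ is prime to $p$. It is sent to $c(t+t^{-1})+a$ for some $a\in T_0$. By Lemma \ref{lem:cheb}, $f^p$ cannot divide $\theta(f)$.
\end{proof}

\subsection{Integral forms}

\begin{theorem}
\label{thm:integral}
\leavevmode
\begin{enumerate}
\item There are $2^{\aleph_0}$ forms of $MU$ such that, for every prime $p$, their $p$-completions are pairwise inequivalent as $H_\infty$ rings. None of them receives an $\EE_7$ map from the standard $MU$.
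\item There are $2^{\aleph_0}$ forms of $MU$ which are pairwise inequivalent as $\EE_3$ rings, and whose $p$-completions are $\EE_\infty$ equivalent to the standard form for every prime $p$.
\end{enumerate}
\end{theorem}

\begin{pro``````latex
\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CP}{\mathbb{C}P^\infty}
\newcommand{\MUp}{MU^\wedge_p}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Fr}{\operatorname{Fr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
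\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cyclic power operations and exotic $\EE_\infty$ structures on complex bordism}

\begin{abstract}
We show that the $\EE_\infty$ ring structure on the complex bordism spectrum is not unique: the homotopy ring spectrum $MU$ has $2^{\aleph_0}$ refinements to an $\EE_\infty$ ring, no two of which become equivalent after completion at any prime. We tell them apart by solving the equation that expresses the cyclic power operation on the homology of $BU$ as a norm along a level structure. We also show that $MU$, and each of its $p$-completions, has a unique $\EE_n$ structure exactly when $n=2$. At odd primes, we construct a continuum of $\EE_\infty$ structures which differ as $\EE_3$ rings although their Steenrod and Dyer--Lashof operations agree.
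\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many of the basic ring spectra of chromatic homotopy theory carry only one highly structured multiplication. Morava $E$-theories \cite{GH} and $KU$ \cite{BR} have unique $\EE_\infty$ structures, and Basterra and Mandell \cite{BaM} showed that $BP$ has a unique $\EE_4$ structure. A theorem of Chadwick and Mandell \cite{CM} implies that $MU$ has a unique $\EE_2$ structure. On the other hand, Hahn and Yuan \cite{HY} found that \emph{periodic} complex bordism has two different $\EE_\infty$ structures, one as a Thom spectrum and one as Snaith's $\Sigma^\infty_+BU[\beta^{-1}]$. Following a remark of Lawson about $MU^{tS^1}$, they asked for a catalogue of such ``forms''; see \cite{CL,QZ} for recent work on these rings. The exotic examples come from inverting a class or from a Tate construction, and so they leave open the more basic question of whether the $\EE_\infty$ structure on $MU$ itself is unique. We know of no earlier example of a second one.

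Here we answer this question in the negative, both integrally and at each prime. Our tool is Li's description \cite{Li} of the cyclic power operation on the homology of $BU$: it sends the universal function $h$ on the formal group to its norm along a level structure. In \cite{Li}, this formula is moved along $\EE_\infty$ maps and combined with Waring's formula in order to evaluate operations. We use it in the same way, but we also treat it as an \emph{equation} for the function. The solutions form a Galois representation which is an invariant of an $\EE_\infty$ ring. The results are summarized in \ref{sec:intro-infty} and \ref{sec:intro-n}.

\subsection{$\EE_\infty$ forms of $MU$}
\label{sec:intro-infty}

By a \emph{form} of $MU$ we mean an $\EE_\infty$ ring which is isomorphic to $MU$ as a homotopy ring spectrum, and similarly for $\MUp$. We count two forms as the same if there is any $\EE_\infty$ equivalence between them, so that no examples arise merely from transporting the standard structure along a ring automorphism.

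\begin{thm*}[Theorems \ref{thm:twisted} and \ref{thm:integral}]
For every prime $p$ there are forms $R_\lambda$ of $\MUp$, indexed by $\lambda\in\ZZ_p^\times$, which are pairwise inequivalent even as $H_\infty$ rings. There are $2^{\aleph_0}$ forms of $MU$, no two of which become equivalent after completion at any prime, and none of which receives an $\EE_\infty$ map from the standard $MU$.
\end{thm*}

To construct $R_\lambda$, we first find a form of $\MUp$ which has a spherical group ring as a tensor factor. Multiplication by $\lambda$ acts on that factor, and we twist by this automorphism along $\FF_p\subset\overline{\FF}_p$. The main calculation, Theorem \ref{thm:coherent}, finds all solutions of the norm equation in the homology of a product of copies of $BU$. It lets us recover $\lambda$ as an eigenvalue of Frobenius.

\subsection{$\EE_n$ forms of $MU$}
\label{sec:intro-n}

One can next ask for which amounts of commutativity uniqueness fails. Define $\EE_n$ forms in the same way.

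\begin{thm*}[Theorem \ref{thm:En}]
Let $1\leq n\leq\infty$. All $\EE_n$ forms of $MU$ are equivalent if and only if $n=2$. The same holds for $\MUp$, for every prime $p$.
\end{thm*}

In particular, the uniqueness theorem for $BP$ has no analogue for $MU$. At odd primes, the failure at $n=3$ is already uncountable, and ordinary homology does not account for it:

\begin{thm*}[Theorem \ref{thm:chebyshev}]
For $p$ odd, there are $2^{\aleph_0}$ forms of $\MUp$ which are pairwise inequivalent as $\EE_3$ rings, but whose mod $p$ homology rings are isomorphic, compatibly with all Steenrod and Dyer--Lashof operations.
\end{thm*}

These are separated by the power operation on $MU$-homology. There is also a purely global source of examples: Theorem \ref{thm:integral} gives $2^{\aleph_0}$ forms of $MU$ which are standard at every prime and pairwise inequivalent as $\EE_3$ rings. We do not claim a classification of all forms.

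Several of our ingredients have precedents. The relation between power operations and norms goes back to Quillen \cite{Qui}, Ando \cite{And}, and Ando--Hopkins--Strickland \cite{AHS}, and Hahn and Yuan use a norm equation with constant coefficients for their obstruction. The mod $p$ formulas of Lemma \ref{lem:kochman} are due to Kochman \cite{Koc} (see also \cite{Pri}). Twisting by Frobenius is how Morava \cite{Mor} obtains forms of $K$-theory, and our global examples imitate Rector's loop structures on $S^3$ \cite{Rec}. The Thom spectrum over $Sp/U$ was considered by Baker, Gilmour, and Reinhard \cite{BGR}, and Baker and Morava \cite{BMo} showed that $MU\simeq MSp\otimes\Sigma^\infty_+Sp/U$ away from $2$. Finally, Theorem \ref{thm:chebyshev} is modeled on the two $\lambda$-ring structures on $\ZZ[y]$, the toric one and the Chebyshev one \cite{Cla}.

\section{Preliminaries}

Throughout, $p$ is a prime, $H_*(-)$ is homology with $\FF_p$ coefficients, and $\kk=\overline{\FF}_p$. A class of degree $2j$ has \emph{weight} $j$. We write $E[X]$ for $E\otimes\Sigma^\infty_+X$.

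\subsection{Power operations}
\label{sec:powerops}

Let $MP$ be the $\EE_\infty$ Thom spectrum of $J\colon BU\times\ZZ\to\mathrm{Pic}(\bS)$, so that $MP_*=MU_*[u^{\pm1}]$. Dividing by powers of $u$, we identify $MP_0(R)$ with $\bigoplus_jMU_{2j}(R)$. Let $\GG$ be the formal group over $MP_0$, with its coordinate $x$. Put $\langle p\rangle(x)=[p](x)/x$, and let $v_1$ be the coefficient of $x^p$ in $[p](x)$.

Suppose $T$ is an $\EE_\infty$ $MP$-algebra whose homotopy is even and $p$-torsion free. Its additive cyclic power operation is a ring homomorphism
\[P\colon T_0\to T^0(BC_p)/I_{\mathrm{tr}}=T_0[[z]]/\langle p\rangle(z).\]
The target carries the universal level structure on $\GG$, whose points have coordinates $[a](z)$ for $a\in\FF_p$. Given a power series $e$ over $T_0$, let $e^P$ be the result of applying $P$ to its coefficients. Here is the formula on which our calculations rest.

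\begin{fact}[{\cite[Section 3]{Li}}]
\label{fact:norm}
Write $MP_0(MP)=MP_0[b_0^{\pm1},b_1,b_2,\ldots]$, where the coordinate of the right factor is $b_0\,x\,h(x)$ with $h(x)=1+b_1x+b_2x^2+\cdots$. Let $x'=\prod_{a\in\FF_p}(x+_\GG[a](z))$. Then
\[P(b_0)=b_0^p\prod_{a\in\FF_p}h([a](z)),\qquad h^P(x')=\prod_{a\in\FF_p}\frac{h(x+_\GG[a](z))}{h([a](z))}.\]
The second formula also holds in $MP_0(BU)\cong MP_0(MU)=MP_0[b_1,b_2,\ldots]$.
\end{fact}

We use two reductions of $P$. The first is its leading term. Recall that $P$ is restricted from the total operation $T_0\to T^0(B\Sigma_p)$. Localized at $p$, the first reduced cohomology group of $B\Sigma_p$ with coefficients in $T_0$ is $T_0/p$ in degree $2p-2$, and it restricts isomorphically to $BC_p$. Also, the $z$-adic associated graded of the target of $P$ is $(T_0/p)[z]$. So there is a unique $\theta(f)\in T_0/p$ with
\[P(f)\equiv f^p+\theta(f)z^{p-1}\mod z^p.\]
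Since $P$ is a ring homomorphism and $p\equiv-v_1z^{p-1}$ mod $z^p$ in its target, we have
\begin{equation}
\label{eq:theta}
\theta(fg)=f^p\theta(g)+g^p\theta(f),\qquad
\theta\Bigl(\sum f_i\Bigr)=\sum\theta(f_i)+v_1\,\frac{(\sum f_i)^p-\sum f_i^p}{p}.
\end{equation}
In particular, $\theta(f)$ depends only on $f$ mod $p^2$.

The second reduction is to ordinary homology. Let $R$ be an $\EE_\infty$ ring with $H_*(R)$ even. Then $H_*(R)$ is $\pi_0$ of the $\EE_\infty$ ring $(MP\otimes_{MU}H\FF_p)\otimes R$, in which the transfer vanishes, and we get a ring homomorphism
\[P\colon H_*(R)\to H_*(R)[[z]],\qquad P(f)=\sum_{i\geq0}Q_i(f)z^{(p-1)i}.\]
Up to sign, $Q_i$ is the Dyer--Lashof operation taking weight $j$ to weight $pj+(p-1)i$. We have $Q_0(f)=f^p$, and $Q_1$ is the reduction of $\theta$. We extend $P$ to $H_*(R;\kk)$ by setting $P(c)=c^p$ for $c\in\kk$.

All of these operations commute with $H_\infty$ maps. For $\EE_n$ maps, we have the following.

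\begin{lemma}
\label{lem:natural}
Let $R\to R'$ be an $\EE_n$ map between $\EE_\infty$ rings for which the operations in question are defined. If $n\geq2i+1$, then it commutes with $Q_i$ on $H_*(-)$. If $n\geq3$, then it commutes with $\theta$ on $MP_0(-)$.
\end{lemma}

\begin{proof}
An $\EE_n$ map commutes with the restriction of the total operation to $\mathrm{Conf}_p(\mathbb{R}^n)/\Sigma_p$. By F.~Cohen's calculation \cite[Chapter III]{CLM}, the mod $p$ homology of this space for $n=2i+1$ maps isomorphically onto the part of $H_*(B\Sigma_p)$ in degrees at most $2(p-1)i$. This gives the first claim. For $i=1$, it shows that the $p$-local reduced $T^0$-cohomology of this space is $T_0/p$, and that restriction from $B\Sigma_p$ records exactly the leading term $\theta(f)$.
\end{proof}

\subsection{Forms of $MU$}

\begin{defn}
An \emph{$\EE_n$ form} of $MU$ (resp.\ of $\MUp$) is an $\EE_n$ ring which is isomorphic to $MU$ (resp.\ to $\MUp$) as a homotopy ring spectrum. A \emph{form} is an $\EE_\infty$ form. The \emph{standard} form is the one given by the Thom spectrum over $BU$.
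\end{defn}

Let's record how to recognize a form at one prime, and how to assemble forms given at all primes.

\begin{lemma}
\label{lem:recognition}
Let $R$ be a connective $p$-complete $\EE_\infty$ ring with even homotopy. If $H_*(R)$ is polynomial on one generator in each positive weight, then $R$ is a form of $\MUp$.
\end{lemma}

\begin{proof}
Choose a complex orientation $x_R$, with ring map $f\colon MU\to R$. Then $MU_*(R)$ is a polynomial algebra over $\pi_*R$ on classes coming from $MU_*(MU)$; in particular it is even. The Atiyah--Hirzebruch spectral sequence for $(MU/p)_*(R)$ is also even, so $MU_*(R)\to H_*(R)$ is onto. Hence $H_*(R)$ is generated by the Hurewicz image and the classes $f_*(b_j)$.

If $f_*(b_j)$ is decomposable, there must therefore be an $r\in\pi_{2j}R$ with indecomposable Hurewicz image. Replacing $x_R$ by $x_R+rx_R^{j+1}$ adds this image to $f_*(b_j)$ and fixes $f_*(b_i)$ for $i<j$. Doing so for $j=1,2,\ldots$ as needed, we reach an orientation for which $f_*\colon H_*(MU)\to H_*(R)$ is an isomorphism. Its $p$-completion is an equivalence.
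\end{proof}

\begin{lemma}
\label{lem:gluing}
For each prime $p$, let $R^{(p)}$ be an $\EE_\infty$ ring and $f_p\colon\MUp\to R^{(p)}$ an equivalence of homotopy rings. Then there is an $\EE_\infty$ ring $R$, an equivalence of homotopy rings $f\colon MU\to R$, and $\EE_\infty$ equivalences $R^\wedge_p\simeq R^{(p)}$ carrying $f$ to $f_p$.
\end{lemma}

\begin{proof}
Let $\widehat R=\prod_pR^{(p)}$, and let $\hat f\colon MU\to\widehat R$ have components $f_p$. Since $MU_\QQ$ is the free rational $\EE_\infty$ ring on a set of polynomial generators, there is an $\EE_\infty$ map $MU_\QQ\to\widehat R_\QQ$ which agrees with $\hat f_\QQ$ on homotopy groups, and hence as a map of spectra. Set $R=MU_\QQ\times_{\widehat R_\QQ}\widehat R$. The fiber of $R\to\widehat R$ is rational, so $R^\wedge_p\simeq R^{(p)}$. The exact sequence $0\to\ZZ\to\QQ\oplus\widehat\ZZ\to\widehat\ZZ\otimes\QQ\to0$ identifies $\pi_*R$ with $MU_*\subset MU_*\otimes\QQ$. The complex orientations of $MU_\QQ$ and $\widehat R$ agree in $\widehat R_\QQ$, so they lift to one of $R$. The resulting ring map $f$ is the identity on $MU_*$.
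\end{proof}

\section{Operations on mod $p$ homology}

In ordinary homology the formal group is additive, so in this section
\[x'=\prod_{a\in\FF_p}(x+az)=x^p-z^{p-1}x.\]
We first extract formulas for the $Q_i$ from the norm equation, then solve the equation over products of copies of $BU$, and finally turn to the two spaces from which our forms are built.

\subsection{Coherent series}

\begin{defn}
Let $R$ be an $\EE_\infty$ ring with $H_*(R)$ even. A series $e(x)=1+e_1x+e_2x^2+\cdots$ with $e_j\in H_{2j}(R;\kk)$ is \emph{coherent} if
\begin{equation}
\label{eq:coherent}
e^P(x')=\prod_{a\in\FF_p}\frac{e(x+az)}{e(az)}.
\end{equation}
Let $\Coh(R)$ be the set of coherent series. Define $\sigma_j(e)$ by $x\frac{d}{dx}e(x)=e(x)\sum_{j\geq1}\sigma_j(e)x^j$.
\end{defn}

The set $\Coh(R)$ is a group under multiplication, and each $\sigma_j$ takes products to sums. Since $e^{p^N}\equiv1$ mod $x^{p^N}$, we can raise series to $p$-adic powers, so $\Coh(R)$ is a $\ZZ_p$-module. It is stable under $x\mapsto cx$ for $c\in\FF_p^\times$. It is also stable under the automorphism $\Fr$ of $H_*(R;\kk)=H_*(R)\otimes\kk$ which is the identity on $H_*(R)$ and the Frobenius on $\kk$. The pair $(\Coh(R),\Fr)$ depends only on the $H_\infty$ ring $R$.

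By Fact \ref{fact:norm}, the series $h$ over $H_*(BU)\cong H_*(MU)$ is coherent. We write $s_j=\sigma_j(h)$. This class is primitive in $H_*(BU)$, and $s_j\equiv jb_j$ mod decomposables.

\begin{lemma}
\label{lem:kochman}
Let $e$ be coherent and let $\sigma_j=\sigma_j(e)$. Then:
\begin{enumerate}
\item $Q_i(\sigma_j)=\binom{j+i-1}{i}\sigma_{pj+(p-1)i}$ for $i\geq0$.
\item If $1\leq j\leq p-1$, then $Q_{pi}(\sigma_j)=\sigma_{j+(p-1)i}^p$ for $i\geq 0$. In particular, $Q_{pj}(\sigma_j)=\sigma_j^{p^2}$.
\item In $H_*(BU)$, $Q_i(b_j)\equiv-\binom{j+i-1}{j}b_{pj+(p-1)i}$ mod decomposables for $i\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We need a version of Waring's formula at the prime $p$. Taking the logarithmic derivative of $\prod_a(t-x-az)=t^p-z^{p-1}t-x'$ with respect to $t$ gives
\[\sum_{a\in\FF_p}\frac1{t-x-az}=\frac{-z^{p-1}}{t^p-z^{p-1}t-x'}.\]
Expanding in $t^{-1}$ and matching coefficients of $t^{-n-1}$, we find
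\begin{equation}
\label{eq:waring}
\sum_{a\in\FF_p}(x+az)^n=-\sum_{\substack{j\geq0,\ i\geq1\\ pj+(p-1)i=n}}\binom{j+i-1}{j}z^{(p-1)i}(x')^j.
\end{equation}
The logarithmic derivative of \eqref{eq:coherent} with respect to $x$ is
\[-z^{p-1}\sum_{j\geq1}P(\sigma_j)(x')^{j-1}=\sum_{n\geq1}\sigma_n\sum_{a\in\FF_p}(x+az)^{n-1}.\]
Substitute \eqref{eq:waring} and compare powers of $x'$ to get (1). The case $i=0$ says $\sigma_{pj}=\sigma_j^p$. Since $\binom{pi+j-1}{pi}\equiv1$ mod $p$ for $1\leq j\leq p-1$, (2) follows. For (3), note that mod decomposables \eqref{eq:coherent} reads $\sum_jP(b_j)(x')^j=\sum_nb_n\sum_a((x+az)^n-(az)^n)$, and apply \eqref{eq:waring} again.
\end{proof}

\subsection{The case of $BU^{\times r}$}

Let $h_1,\ldots,h_r$ be the copies of $h$ over $H_*(BU^{\times r};\kk)$. Denote the coefficient of $x^j$ in $h_\alpha$ by $b_{\alpha,j}$, and put $s_{\alpha,j}=\sigma_j(h_\alpha)$.

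\begin{theorem}
\label{thm:coherent}
Every coherent series over $H_*(BU^{\times r};\kk)$ has the form
\[\prod_{\alpha=1}^r\prod_{c\in\FF_p^\times}h_\alpha(cx)^{n_{\alpha,c}},\qquad n_{\alpha,c}\in\ZZ_p.\]
\end{theorem}

\begin{rmk}
What matters for us is that no new solutions appear over $\kk$: all of these series are fixed by $\Fr$. This is why the twists of Section \ref{sec:twisted} cannot be undone by a change of generators.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:coherent}]
Let $e$ be coherent. We will show that, after dividing by a product as above with integer exponents, $e$ is the $p$-th power of a series $\tilde e$. Our ring is a domain, so $\tilde e$ is again coherent. The theorem then follows by iterating.

\emph{Step 1: for $1\leq j\leq p-1$, the class $f=\sigma_j(e)$ is an $\FF_p$-linear combination of the $s_{\alpha,j}$.} As polynomial generators we use the $s_{\alpha,n}$ with $p\nmid n$ and the $b_{\alpha,n}$ with $p\mid n$. For reasons of weight, $f$ is a polynomial of degree less than $p$ in the $s_{\alpha,n}$ with $n<p$. To see that it is linear, it is enough to show that $\partial^2f/\partial s\,\partial\tilde s=0$ whenever $s=s_{\alpha,l}$ and $\tilde s=s_{\beta,m}$ with $l+m\leq j$. Such pairs exist only for $p$ odd.

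By Lemma \ref{lem:kochman}(1),
\[g=Q_{p-l}(s)=\tbinom{p-1}{p-l}s_{\alpha,\,pl+(p-1)(p-l)},\qquad
\tilde g=Q_l(\tilde s)=\tbinom{m+l-1}{l}s_{\beta,\,pm+(p-1)l}.\]
Both binomial coefficients are units, and the two weights are congruent to $l$ and $-l$ mod $p$. After rescaling, $g$ and $\tilde g$ are thus two different members of our set of generators. Now let $n<p$ and $0\leq i\leq p$. If $i\in\{0,p\}$, then $Q_i(s_{\gamma,n})$ is a $p$-th power. Otherwise it is a multiple of the generator $s_{\gamma,\,pn+(p-1)i}$, whose weight determines $n$ and $i$. So, writing $Z=z^{p-1}$ and working mod $Z^{p+1}$, we have
\[\frac{\partial P(s)}{\partial g}=Z^{p-l},\qquad\frac{\partial P(\tilde s)}{\partial\tilde g}=Z^{l},\]
and all other derivatives of the $P(s_{\gamma,n})$ with respect to $g$ or $\tilde g$ vanish. Applying the chain rule to $P(f)$ and taking the coefficient of $Z^p$ gives
\[\frac{\partial^2Q_p(f)}{\partial g\,\partial\tilde g}=\left(\frac{\partial^2f}{\partial s\,\partial\tilde s}\right)^p.\]
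The left side is zero, since $Q_p(f)$ is a $p$-th power by Lemma \ref{lem:kochman}(2). Hence $f=\sum_\alpha c_\alpha s_{\alpha,j}$ with $c_\alpha\in\kk$. The identity $Q_{pj}(f)=f^{p^2}$, which also holds for each $s_{\alpha,j}$, now gives $c_\alpha^p=c_\alpha^{p^2}$. So $c_\alpha\in\FF_p$.

\emph{Step 2: after division, $e$ is a series in $x^p$ whose coefficients are killed by $Q_1$.} We have $\sigma_j(h_\alpha(cx))=c^js_{\alpha,j}$, and the matrix $(c^j)$ with $c\in\FF_p^\times$ and $1\leq j\leq p-1$ is invertible. By Step 1, we can divide $e$ by a product of the $h_\alpha(cx)$ so that $\sigma_1(e)=\cdots=\sigma_{p-1}(e)=0$. Then every $\sigma_n(e)$ vanishes by Lemma \ref{lem:kochman}(2), and $e$ is a series in $x^p$. Differentiating \eqref{eq:coherent} with respect to $z$ gives $\sum_n\frac{\partial P(e_{pn})}{\partial z}(x')^{pn}=0$, so $Q_1(e_{pn})=0$ for all $n$.

\emph{Step 3: if $Q_1(f)=0$, then $f$ is a $p$-th power.} This time use the generators $b_{\alpha,n}$. Since $P$ is a ring homomorphism,
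\[Q_1(f)=\sum_{\alpha,n}\left(\frac{\partial f}{\partial b_{\alpha,n}}\right)^pQ_1(b_{\alpha,n}).\]
Suppose some $\partial f/\partial b_{\alpha,n}$ is nonzero, and choose one with $n$ maximal. By Lemma \ref{lem:kochman}(3), the derivative of $Q_1(f)$ with respect to $b_{\alpha,\,pn+p-1}$ is $-(\partial f/\partial b_{\alpha,n})^p\neq0$, a contradiction. So all partial derivatives of $f$ vanish, and $f$ is a $p$-th power because $\kk$ is perfect.

Steps 2 and 3 together show that $e=\tilde e^{\,p}$.
\end{proof}

\subsection{The case of $BSp$ and $Sp/U$}

Consider the infinite loop maps $BSp\to BU$ and $Sp/U\to BU$. The first forgets the quaternionic structure, and the second is the fiber of quaternionification $BU\to BSp$. Their effect on homology is classical, and we recall it in the shape we need.

\begin{lemma}
\label{lem:sp}
Both maps are injective on mod $p$ homology.
\begin{enumerate}
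\item $H_*(BSp)$ is polynomial on the coefficients of $x^2,x^4,\ldots$ in $h(x)h(-x)$.
\item For $p=2$, $H_*(Sp/U)=\FF_2[s_1,s_3,s_5,\ldots]$.
\item For $p$ odd, $H_*(Sp/U)$ contains all coefficients of $h(x)/h(-x)$, and it is polynomial on those of odd weight.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $H_*(BSp)$ is polynomial on the reduced homology of $\mathbb{H}P^\infty$, onto which that of $\CP$ surjects. The composite $\CP\to BSp\to BU$ classifies $L+\bar L-2$, where $L$ is the tautological bundle. So the generators map to the coefficients in (1). These are $b_j^2$ for $p=2$, and $2b_{2j}$ mod decomposables for $p$ odd, so they are algebraically independent.

Dually, quaternionification sends the generators of $H^*(BSp)$ to $c_j^2$ for $p=2$, and to $\pm2c_{2j}$ mod decomposables for $p$ odd. Thus $H^*(BU)$ is free over $H^*(BSp)$, and by the Eilenberg--Moore spectral sequence $H^*(Sp/U)$ is the quotient of $H^*(BU)$ by these classes. So $H_*(Sp/U)$ is a subring of $H_*(BU)$ with the Poincar\'e series of a polynomial ring on one generator in each odd weight. For $p=2$ it contains the $s_j$, because primitive classes annihilate the ideal $(c_1^2,c_2^2,\ldots)$. For $p$ odd it contains the coefficients of $h(x)/h(-x)$, because $L-\bar L$ has trivial quaternionification. In odd weights these classes are indecomposable in $H_*(BU)$, so (2) and (3) follow by counting dimensions.
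\end{proof}

We now take the Thom spectrum over one of the two spaces and the group ring on the other. Put
\[(X,Y)=\begin{cases}(Sp/U,\ BSp)&\text{if }p=2,\\(BSp,\ Sp/U)&\text{if $p$ is odd,}\end{cases}
\qquad\qquad R=(MX[Y])^\wedge_p,\]
where $MX$ is the $\EE_\infty$ Thom spectrum of $X\to BU\to\mathrm{Pic}(\bS)$. From here on, the unadorned letter $R$ means this ring. The $\EE_\infty$ map $MX[Y]\to MU[BU]$ and the Thom isomorphism give an inclusion
\begin{equation}
\label{eq:inclusion}
H_*(R)=H_*(X)\otimes H_*(Y)\subset H_*(BU\times BU)
\end{equation}
which commutes with $P$.

\begin{prop}
\label{prop:R}
The ring $R$ is a form of $\MUp$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:sp}, $H_*(R)$ is polynomial on one generator in each positive weight. We chose $X$ so that $H_*(MX)$ contains an indecomposable of $H_*(MU)$ in each weight $p^i-1$. Let $\mathcal A$ be the Steenrod algebra and $(\beta)$ the two-sided ideal generated by the Bockstein. The image of $H_*(MU)$ in $\mathcal A_*$ is the dual of $\mathcal A/(\beta)$, which is polynomial on classes of weights $p^i-1$, so $H_*(MX)$ maps onto it. By \cite[Theorem 4.4]{MM}, $H^*(MX)$ is then free over $\mathcal A/(\beta)$ on even generators. The Adams spectral sequence of $MX$ is therefore concentrated in even stems \cite{Mil}, and $\pi_*MX_{(p)}$ is even. Since $Y$ has even homology, $\pi_*R$ is even as well. Now apply Lemma \ref{lem:recognition}.
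\end{proof}

\section{Example calculations}

Before constructing the families, let's work through two small calculations. The first already shows that uniqueness fails at $p=2$, and the second is the basis for Section \ref{sec:chebyshev}.

\subsection{The operations $Q_1$ and $Q_3$ on $M(Sp/U)[BSp]$}

\begin{prop}
\label{prop:two}
Let $p=2$. Let $R'$ be a form of $MU^\wedge_2$ with an isomorphism of graded $\kk$-algebras $H_*(R';\kk)\cong H_*(R;\kk)$ commuting with $P$; for example, $R'=R$. Then $R'$ is not $\EE_3$ equivalent to the standard form, and there is no $\EE_7$ map from the standard $MU$ to $R'$.
\end{prop}

\begin{proof}
Lemma \ref{lem:kochman}(3) shows that in $H_*(MU)$,
\[Q_3(b_1)\equiv b_5\equiv Q_1(b_2)\quad\text{mod decomposables.}\]
Under \eqref{eq:inclusion}, the weight $2$ part of $H_*(R;\kk)$ is spanned by the squares $s_{1,1}^2$ and $b_{2,1}^2$. So $Q_1$ vanishes on it, and the first claim follows from Lemma \ref{lem:natural}.

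Suppose $f\colon MU\to R'$ is an $\EE_7$ map. The class $b_1$ has nonzero image under $MU\to R'\to H\FF_2$, so $f_*(b_1)=cs_{1,1}$ with $c\neq0$. Then $Q_3(f_*b_1)=c^2s_{1,5}$ is indecomposable, while $Q_1(f_*b_2)=0$. This contradicts the displayed relation.
\end{proof}

\subsection{The operation $\theta$ on $t+t^{-1}$}

Let $T$ be as in Section \ref{sec:powerops}, and consider the group ring $T[\ZZ]$, with $\pi_0=T_0[t^{\pm1}]$. Since $\ZZ$ is discrete, $P(t)=t^p$, and so $\theta(t)=\theta(t^{-1})=0$. The sum of these two classes behaves differently.

\begin{lemma}
\label{lem:cheb}
Suppose that $p$ is odd and that $T_0/p$ is a domain in which $v_1\neq0$. Let $f=c(t+t^{-1})+a$, where $a,c\in T_0$ and $c\notin pT_0$. Then $f^p$ does not divide $\theta(f)$ in $(T_0/p)[t^{\pm1}]$.
\end{lemma}

\begin{proof}
From \eqref{eq:theta},
\[\theta(f)=\theta(c)(t^p+t^{-p})+\theta(a)+v_1\,\frac{f^p-c^pt^p-c^pt^{-p}-a^p}{p}.\]
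Only exponents between $-p$ and $p$ occur. If this is a multiple of $f^p\equiv c^p(t^p+t^{-p})+a^p$, it must therefore be a constant multiple, and the coefficients of $t^{p-1}$ and $t^{p-2}$ must vanish. These coefficients are
\[v_1c^{p-1}a\qquad\text{and}\qquad v_1\left(c^p+\tfrac{p-1}2c^{p-2}a^2\right).\]
If the first is zero then $a=0$ in $T_0/p$, and then the second is not zero.
\end{proof}

\section{Results for $\MUp$ and $MU$}

\subsection{All primes: twisted forms}
\label{sec:twisted}

Let $\bS_\kk$ be the spherical Witt vectors of $\kk$ \cite[Example 5.2.7]{Lur}. This is a $p$-complete $\EE_\infty$ ring with $\pi_0\bS_\kk=W(\kk)$ and $H\FF_p\otimes\bS_\kk=H\kk$, whose underlying spectrum is the completion of a sum of copies of $\bS$. It has an automorphism $\varphi$ lifting the Frobenius. We use the following version of Lang's theorem.

\begin{fact}[see {\cite[Section 4.1]{Kat}}]
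\label{fact:lang}
Let $V$ be a finite free $W(\kk)$-module and $F\colon V\to V$ a $\varphi$-semilinear bijection. Then $F-1$ is surjective, and $\ker(F-1)\otimes_{\ZZ_p}W(\kk)\to V$ is an isomorphism.
\end{fact}

A unit $\lambda\in\ZZ_p^\times$ acts naturally on every $p$-complete spectrum. In particular it acts on $Y^\wedge_p$ and $BU^\wedge_p$ by compatible infinite loop maps. Since $R=(MX[Y^\wedge_p])^\wedge_p$, we get an $\EE_\infty$ automorphism $[\lambda]$ of $R$. In terms of \eqref{eq:inclusion}, its effect on homology is
\begin{equation}
\label{eq:lambda}
h_1\mapsto h_1,\qquad h_2\mapsto h_2^\lambda.
\end{equation}
Indeed, multiplication by an integer $n$ on $BU$ sends the grouplike series $h$ to $h^n$, and multiplication by an element of $p^N\ZZ_p$ sends it to a series congruent to $1$ mod $x^{p^N}$.

\begin{defn}
Let $R_\kk=(R\otimes\bS_\kk)^\wedge_p$. Define $R_\lambda$ to be the equalizer, in $\EE_\infty$ rings, of the identity and the automorphism $[\lambda]\otimes\varphi$ of $R_\kk$.
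\end{defn}

\begin{theorem}
\label{thm:twisted}
For every prime $p$ and every $\lambda\in\ZZ_p^\times$, the ring $R_\lambda$ is a form of $\MUp$. If $R_\lambda$ and $R_{\lambda'}$ are equivalent as $H_\infty$ rings, then $\lambda=\lambda'$. If $\lambda\neq1$, then $R_\lambda$ is not $H_\infty$ equivalent to the standard form.
\end{theorem}

\begin{rmk}
For $p$ odd, one can see $\lambda$ mod $p$ in a single operation. By the proof below, $H_2(R_\lambda)$ is spanned by $y=cs_{2,1}$, where $c\in\kk^\times$ satisfies $\lambda c^p=c$. Lemma \ref{lem:kochman}(2) then gives
\[Q_p(y)=c^ps_{2,1}^{p^2}=\lambda\,y^{p^2},\]
whereas $Q_p(b_1)=b_1^{p^2}$ in the standard form.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
The groups $\pi_nR_\kk=\pi_nR\otimes_{\ZZ_p}W(\kk)$ are finite free, and $[\lambda]\otimes\varphi$ acts on them by semilinear bijections. By Fact \ref{fact:lang}, $\pi_*R_\lambda$ is the ring of fixed points, so $R_\lambda$ is even and connective, and the $\EE_\infty$ map $R_\lambda\otimes\bS_\kk\to R_\kk$ is a $p$-adic equivalence. Taking homology, we obtain an isomorphism of graded $\kk$-algebras
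\begin{equation}
\label{eq:basechange}
H_*(R_\lambda;\kk)\cong H_*(R;\kk)
\end{equation}
which commutes with $P$. Lifts of a basis of the indecomposables of $H_*(R_\lambda)$ are polynomial generators over $\kk$, and hence over $\FF_p$. So $R_\lambda$ is a form by Lemma \ref{lem:recognition}.

For any form $R'$, consider the set of eigenvalues of Frobenius
\[\Lambda(R')=\{\mu\in\ZZ_p:\Fr(e)=e^\mu\text{ for some }e\in\Coh(R')\text{ with }e\neq1\}.\]
This is an invariant of the $H_\infty$ ring $R'$. Note that series with constant term $1$ over a domain of characteristic $p$ form a torsion free $\ZZ_p$-module. Theorem \ref{thm:coherent} with $r=1$ therefore gives $\Lambda(\MUp)=\{1\}$ for the standard form.

Under \eqref{eq:basechange}, the automorphism $\Fr$ of the left side corresponds to $[\lambda]_*\otimes\varphi$, since both are $\varphi$-semilinear and fix $H_*(R_\lambda)$. By \eqref{eq:inclusion} and Theorem \ref{thm:coherent} with $r=2$, every $e\in\Coh(R_\lambda)$ can be written as $e^{(1)}e^{(2)}$, where $e^{(\alpha)}$ is a product of $p$-adic powers of the series $h_\alpha(cx)$. By \eqref{eq:lambda},
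\[\Fr(e)=e^{(1)}\bigl(e^{(2)}\bigr)^\lambda.\]
Suppose this equals $e^\mu$. Specializing $h_2$ to $1$ gives $(e^{(1)})^{\mu-1}=1$, and specializing $h_1$ to $1$ gives $(e^{(2)})^{\mu-\lambda}=1$. If $e\neq1$, it follows that $\mu\in\{1,\lambda\}$.

On the other hand, $\lambda$ does occur. By Lemma \ref{lem:sp}, we can take $e=h_2(x)^2$ if $p=2$, and $e=h_2(x)/h_2(-x)$ if $p$ is odd. So $\Lambda(R_\lambda)\cup\{1\}=\{1,\lambda\}$, which proves the remaining claims.
\end{proof}

\subsection{Odd primes: Chebyshev forms}
\label{sec:chebyshev}

Let $N=MSO[\frac12]$, an $\EE_\infty$ $MU$-algebra. Both $\pi_*N$ and, for $p$ odd, $H_*(N)$ are polynomial on one generator in each positive even weight. We will adjoin the missing generators, making a choice in each odd weight $j\geq3$.

Let $\Gamma$ be a commutative monoid with a weight homomorphism $\Gamma\to\ZZ$. Let $MU\{\Gamma\}$ be the $\EE_\infty$ Thom spectrum over $(BU\times\ZZ)\times_\ZZ\Gamma$, and put $N\{\Gamma\}=N\otimes_{MU}MU\{\Gamma\}$. This construction is functorial in $\Gamma$. The evident map $MU\{\Gamma\}\to MP[\Gamma]$ is the inclusion of a summand, and it shows that $\pi_*N\{\Gamma\}$ is the monoid algebra of $\Gamma$ over $\pi_*N$, with elements of $\Gamma$ in their given weights.

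Take symbols $w$ of weight $1$ and $t$ of weight $0$, and consider the monoids
\[\Gamma_j=\{w^at^b:a\geq j|b|\}\ \supset\ \Gamma_j^+=\{w^at^b:a\geq jb\geq0\}\ \supset\ w^\NN.\]
The group $C_2$ acts on $\Gamma_j$ by $t\mapsto t^{-1}$, fixing $w^\NN$. We get two $\EE_\infty$ algebras over $N\{w^\NN\}$, each with a distinguished class $y_j$ of weight $j$:
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{lll}
\toprule
toric & $A_j=N\{\Gamma_j^+\}$ & $y_j=w^jt$\\
Chebyshev & $B_j=N\{\Gamma_j\}^{hC_2}$ & $y_j=w^j(t+t^{-1})$\\
\bottomrule
\end{tabular}
\end{center}
Both have homotopy ring $(\pi_*N)[w,y_j]$. For $B_j$, the homotopy is the ring of invariants because $2$ is invertible. This ring has a basis consisting of the $w^a$ and the $w^a(t^b+t^{-b})$ with $a\geq jb>0$, which is unitriangular with respect to the monomials $w^{a-jb}y_j^b$.

For a subset $S\subset\{3,5,7,\ldots\}$, let $D_S$ be the tensor product over $N\{w^\NN\}$ of the $B_j$ for $j\in S$ and the $A_j$ for the other odd $j\geq3$. It is a free $N$-module on the monomials in $w,y_3,y_5,\ldots$.

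\begin{theorem}
\label{thm:chebyshev}
Let $p$ be odd. Each $(D_S)^\wedge_p$ is a form of $\MUp$. No two of them are equivalent as $\EE_3$ rings, and none is $\EE_3$ equivalent to the standard form. The rings $H_*(D_S)$ are all isomorphic, compatibly with the Steenrod and Dyer--Lashof operations.
\end{theorem}

\begin{proof}
The homotopy of $D_S$ is even and $H_*(D_S)=H_*(N)[w,y_3,y_5,\ldots]$, so the first claim follows from Lemma \ref{lem:recognition}.

We next compute $P$ on monoid elements. An element $\gamma\in\Gamma$ of weight $j>0$ determines an $\EE_\infty$ map $MU\{j\NN\}\to N\{\Gamma\}$. The source also maps to $MU\{\ZZ\}=MP$, and this identifies its $MP$-homology with the summand $MP_0[b_0^j,b_1,b_2,\ldots]$ of $MP_0(MP)$, the generator of $j\NN$ becoming $b_0^j$. By Fact \ref{fact:norm},
\begin{equation}
\label{eq:monoid}
P(\gamma)=\gamma^p\kappa^j,\qquad\kappa=\prod_{a\in\FF_p}h([a](z)),
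\end{equation}
where the coefficients of $h$ are mapped along $MP_0(MU)\to MP_0(N)$.

In mod $p$ homology the $p$-th power map is additive, so \eqref{eq:monoid} gives $P(y_j)=y_j^p\kappa^j$ in both $H_*(A_j)$ and $H_*(B_j)$. Moreover, $w$ and the $y_j$ are spherical. So the $H_*(N)$-algebra isomorphism $H_*(D_S)\cong H_*(D_{S'})$ matching the generators respects all Steenrod and Dyer--Lashof operations.

It remains to separate the rings. Call $j$ a \emph{toric weight} of a form $R'$ if there is an $f\in MU_{2j}(R')\subset MP_0(R')$ such that the image of $f$ in $H_*(R')$ is indecomposable and $f^p$ divides $\theta(f)$ in $MP_0(R')/p$. By Lemma \ref{lem:natural}, the set of toric weights depends only on the $\EE_3$ ring $R'$. The condition involves only $f$ mod $p^2$, so for $R'=(D_S)^\wedge_p$ we may test it in $MP_0(D_S)$.

The standard form has no toric weights, since there $Q_1$ takes indecomposables to indecomposables by Lemma \ref{lem:kochman}(3). By \eqref{eq:monoid}, the weight $1$ and all odd $j\geq3$ outside $S$ are toric weights of $D_S$. We claim that no $j\in S$ is one. Then $S$ can be recovered from the toric weights, and we are done.

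Let $j\in S$, and let $T=N\otimes_{MU}MP$. Then $T_0/p\cong\pi_*N/p$ is a domain. In it $v_1\neq0$, since $v_1\equiv[\mathbb{C}P^{p-1}]$ mod $p$ and this manifold has signature $1$. We have $T[\ZZ]=N\{w^\ZZ t^\ZZ\}$. Map $B_j$ to this ring using the inclusion of $\Gamma_j$, and map the other factors of $D_S$ to it using $w^at^b\mapsto w^a$. Together with $MP\to T$, this defines a map of $\EE_\infty$ $MP$-algebras
\[MP\otimes D_S\to T[\ZZ].\]
A class $f\in MU_{2j}(D_S)$ with indecomposable image is $cy_j$ plus terms not involving $y_j$, where $c\in\ZZ[\frac12]$ is prime to $p$. It is sent to $c(t+t^{-1})+a$ for some $a\in T_0$. By Lemma \ref{lem:cheb}, $f^p$ cannot divide $\theta(f)$.
\end{proof}

\subsection{Integral forms}

\begin{theorem}
\label{thm:integral}
\leavevmode
\begin{enumerate}
\item There are $2^{\aleph_0}$ forms of $MU$ such that, for every prime $p$, their $p$-completions are pairwise inequivalent as $H_\infty$ rings. None of them receives an $\EE_7$ map from the standard $MU$.
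\item There are $2^{\aleph_0}$ forms of $MU$ which are pairwise inequivalent as $\EE_3$ rings, and whose $p$-completions are $\EE_\infty$ equivalent to the standard form for every prime $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), choose an injection $\iota_p\colon\mathbb{R}\to\ZZ_p^\times$ for each $p$. For each $\rho\in\mathbb{R}$, apply Lemma \ref{lem:gluing} to the forms $R_{\iota_p(\rho)}$. The first claim follows from Theorem \ref{thm:twisted}, and the second from \eqref{eq:basechange} and Proposition \ref{prop:two}.

For (2), choose a unit $c_p\in\ZZ_p^\times$ for each $p\geq5$. Since $2p$ is not a prime power, there is an $r\in\pi_{4p-2}\MUp$ whose Hurewicz image is $(c_p-1)b_{2p-1}$ mod decomposables. Let $x_{MU}$ be the usual orientation. Then $x_{MU}+rx_{MU}^{2p}$ defines a ring endomorphism $f_p$ of $\MUp$ which, mod decomposables, multiplies $b_{2p-1}$ by $c_p$ and fixes the other $b_j$. So $f_p$ is an equivalence. Apply Lemma \ref{lem:gluing} to the standard forms and these $f_p$, with $f_2$ and $f_3$ the identity, to get $f\colon MU\to R'$.

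The indecomposables of $H_*(R';\ZZ)$ in weight $j$ form a copy of $\ZZ$ generated by $g_j=f_*(b_j)$, so $g_j$ is determined by $R'$ up to sign and decomposables. By Lemma \ref{lem:kochman}(3),
\[Q_1(g_1)\equiv-c_p^{-1}g_{2p-1}\quad\text{mod $p$ and decomposables.}\]
By Lemma \ref{lem:natural}, the class of $(c_p)$ in $\prod_{p\geq5}\FF_p^\times/\{\pm1\}$ is therefore an invariant of the $\EE_3$ ring $R'$. This product has $2^{\aleph_0}$ elements, and all of them occur.
\end{proof}

\subsection{$\EE_n$ forms}

\begin{theorem}
\label{thm:En}
Let $1\leq n\leq\infty$. All $\EE_n$ forms of $MU$ are equivalent if and only if $n=2$. The same holds for $\MUp$, for every prime $p$.
\end{theorem}

\begin{proof}
The case $n=2$ is due to Chadwick and Mandell \cite{CM}, who prove that every ring map from $MU$ to an $\EE_2$ ring with even homotopy lifts to an $\EE_2$ map. For $n\geq3$, Proposition \ref{prop:two} and Theorem \ref{thm:chebyshev} give, at every prime, a form of $\MUp$ which is not standard as an $\EE_3$ ring. Lemma \ref{lem:gluing} then gives such a form of $MU$.

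The case $n=1$ needs no power operations, only an example which is not rationally formal. Let $K=\{9,11,13,17,51\}$. For $k\in K$, the number $k+1$ is not a prime power, and no sum of two elements of $K$ lies in $K$. Let
\[S^{103}\to E\to S^{19}\times S^{23}\times S^{27}\times S^{35}\]
be the pullback of the unit tangent bundle of $S^{104}$ along the collapse onto the top cell. This bundle has a section over each of the four spheres, so loop multiplication gives an equivalence of spaces $\prod_{k\in K}\Omega S^{2k+1}\to\Omega E$. Thus $H_*(\Omega E;\ZZ)$ has a basis of ordered monomials in spherical classes $r_k$ of weight $k\in K$. The commutator of two of these comes from a Samelson product in a degree where $\pi_*(\Omega E)\otimes\QQ=0$, so it vanishes. Hence $H_*(\Omega E;\ZZ)=\ZZ[r_k:k\in K]$.

Choose polynomial generators $a_k$ of $MU_*$. For $k\in K$, the Hurewicz image of $a_k$ is $\pm b_k$ mod decomposables. The quotient $M=MU/(a_k:k\in K)$ admits an $\EE_1$ $MU$-algebra structure \cite{Ang}, and $H_*(M;\ZZ)=\ZZ[b_k:k\notin K]$. Consider the $\EE_1$ ring $M[\Omega E]$. Its homotopy and homology are even and torsion free, so maps into it from its tensor square are detected on rational homology. As its homology ring is commutative, it is homotopy commutative. The orientation $x_{MU}+\sum_{k\in K}r_kx_{MU}^{k+1}$ defines a ring map $MU\to M[\Omega E]$ which, mod decomposables, sends $b_k$ to $r_k$ for $k\in K$ and to $b_k$ otherwise. So $M[\Omega E]$ is an $\EE_1$ form of $MU$.

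To see that it is not standard at any prime, complete at $p$, invert $p$, and consider $\pi_*(\QQ_p\otimes_A\QQ_p)$ for the resulting connective $\EE_1$ ring $A$. For the standard form, this is an exterior algebra on one class in each degree $2k+1\geq3$. For $M[\Omega E]$, the bar spectral sequence shows that it is the tensor product of $H_*(E;\QQ_p)$ with a subquotient of the exterior algebra on the classes with $k\notin K$. The Euler class of our bundle is twice a generator. So $H_*(E;\QQ_p)$ is in each degree no larger than the homology of the product of the five spheres, and it is strictly smaller in degree $103$. The two invariants therefore have different dimensions in degree $103$.
\end{proof}

\end{document}
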